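# Sharp stability of the Prékopa–Leindler and Brunn–Minkowski inequalities with constants polynomial in the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that arbitrary measurable functions on $\mathbb R^n$ have deficit $\delta$ in the Prékopa–Leindler inequality with parameter $t\le 1/2$. We prove that, after translation, they are within $Cn^C\sqrt{\delta/t}$ of a single log-concave function in $L^1$. The dependence on $\delta$ and $t$ is optimal, and some power of $n$ is necessary. We deduce a Brunn–Minkowski stability theorem for arbitrary sets with a polynomial constant. We also obtain an affinely invariant remainder term in the transport inequality for log-concave measures.

## 1. Introduction

Fix $t\in(0,1/2]$. Let $f,g,h\ge0$ be measurable functions on $\mathbb R^n$ with

$$h((1-t)x+ty)\ge f(x)^{1-t}g(y)^t\qquad\text{for all }x,y,\tag{1}$$

and suppose that $\int f=\int g=1$ and $\int h\le1+\delta$, where $\delta>0$. The Prékopa–Leindler inequality says that $\int h\ge1$. Equality forces $f,g,h$ to be translates of one log-concave function. The stability problem asks for a quantitative form of this statement.

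### Previous results

For the Brunn–Minkowski inequality and two convex sets, Figalli, Maggi and Pratelli [FMP] proved the sharp rate with a constant polynomial in $n$. Kolesnikov and Milman [KM] improved the power. Barchiesi and Julin [BJ] obtained the sharp rate when only one set is convex. Figalli, van Hintum and Tiba [FHT1] proved it for arbitrary sets, for $\delta$ below a threshold depending on $n$ and $t$, and without polynomial control of the constants.

For functions, estimates with non-sharp exponents appear in [BD, BFR]. The best known results are as follows.

* For arbitrary functions, Figalli, van Hintum and Tiba [FHT2] proved the bound $O_{n,t}(\sqrt\delta)$, with an unspecified constant. They state that $O_n(\sqrt{\delta/t})$ is the expected bound.
* When one of $f,g$ is log-concave, they proved $n^{O(n)}\sqrt{\delta/t}$. Machado and Ramos [MR] improved this to $e^{Cn}\sqrt{\delta/t}$, which is also their bound when both functions are log-concave.

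### New results

Throughout, $C$ and $c$ denote positive absolute constants.

**Theorem 1.** *Under the assumptions above there are a log-concave probability density $G$ and $a\in\mathbb R^n$ such that*

$$\|f(\cdot+a)-G\|_1+\|g-G\|_1+\|h(\cdot+(1-t)a)-G\|_1\le Cn^C\sqrt{\delta/t}.$$

This proves the dependence on $t$ expected in [FHT2] for the Prékopa–Leindler inequality. It also makes the dimensional constant polynomial, with no assumption on $f$ or $g$. The main step is an almost linear bound on the distance to log-concavity.

**Theorem 2.** *If $\varepsilon=\delta/t\le1/2$, there is a log-concave probability density $G$ with*

$$\|g-G\|_1\le C\big(n+\log(1/\varepsilon)\big)^C\varepsilon .$$

**Corollary 3.** *Let $A,B\subset\mathbb R^n$ be measurable with $|A|=|B|=1$. Suppose that $(1-t)A+tB$ has outer measure at most $1+\delta$. Then for some convex set $K$ and some $a$,*

$$|(A-a)\triangle K|+|B\triangle K|\le Cn^C\sqrt{\delta/t}.$$

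For sharpness, let $n$ be even, $A=[0,1]^n$ and $B=[0,e^\theta]^{n/2}\times[0,e^{-\theta}]^{n/2}$. As $\theta\to0$, the deficit is of order $tn\theta^2$ and the distance is of order $n\theta$. So no bound smaller than $c\sqrt{n\delta/t}$ is possible. We do not compute our exponent of $n$, and we do not determine the optimal one.

For a function $V$ put

$$c_V(x,y)=V(y)-V(x)-\nabla V(x)\cdot(y-x).$$

Let $V:\mathbb R^n\to\mathbb R$ be convex, and let $\mu=e^{-V}dx$ be a probability measure with $\int|\nabla V|^2d\mu<\infty$. The optimal transport cost for $c_V$ is at most the relative entropy: $\mathcal W_{c_V}(\mu,\nu)\le \mathrm{Ent}(\nu|\mu)$ [BL, CE]. Cordero-Erausquin [CE] showed that equality holds exactly for translates of $\mu$. He gave a Wasserstein remainder that depends on the Cheeger constant of $\mu$. Our remainder is affinely invariant and has a constant independent of $V$.

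**Corollary 4.** *If $\nu=g\,dx$ has finite second moment and finite relative entropy, then*

$$\mathrm{Ent}(\nu|\mu)-\mathcal W_{c_V}(\mu,\nu)\ge cn^{-C}\inf_a\|g-e^{-V(\cdot-a)}\|_1^2 .$$

### Method

It is observed in [CE] that transporting a measure to itself with cost $c_V$ detects whether $V$ is convex. Section 4 makes this idea quantitative by induction on length scales, losing only an absolute factor at each scale. Section 5 deduces convexity at a polynomially small resolution.

Section 6 removes the resolution error. We project $g$ onto the log-concave functions and disintegrate along the faces of the projection. The projected potential is affine on each face, and there a coarse resolution suffices. Section 7 compares $f$ with $g$ through a multiscale coupling.

## 2. Conventions and standard facts

We write $\mathbb B_r$ for the centered closed ball of radius $r$, and $H(E)=\int_EH$ for a function $H$. Let $\varphi_\sigma$ be the density of $N(0,\sigma^2I)$, and put $\alpha_\sigma=\alpha*\varphi_\sigma$.

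In statements involving a dimension $d$ and a parameter $\varepsilon$, $Q$ denotes any number with

$$Q\ge\max\{Q_0,\ d+\log(1/\varepsilon)\},$$

where $Q_0$ is a large absolute constant. Exponents $C$ may change from line to line.

We use standard optimal transport theory [Mc1, Mc2, Vi]: Kantorovich duality; existence, uniqueness, stability and measurable dependence of Brenier maps; and their almost everywhere Jacobian equation. We also use the following facts.

**(F1)** [Ca] If $D^2V\le AI$ and $D^2W\ge BI>0$, the Brenier map from $e^{-V}$ to $e^{-W}$ is $\sqrt{A/B}$-Lipschitz.

**(F2)** ([Ru]; see [dR, Theorem 1].) For nonempty bounded open sets $A,B\subset\mathbb R$,

$$|A+B|\ge|A|+|B|+\min\{\operatorname{diam}B-|B|,\ |A|,\ |B|\}.$$

**(F3)** [LS] If $\nu$ is a finite log-concave measure supported in $\mathbb B_R$, and $w$ is $M$-Lipschitz on its support, then

$$\min\{\nu(w\le a),\nu(w\ge a+1)\}\le CRM\,\nu(a<w<a+1).$$

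**(F4)** A log-concave probability $\nu$ on $\mathbb R^d$ with covariance at most $2I$ has Cheeger constant at least $c/\sqrt d$ [KLS]. Hence every Lipschitz vector field $v$, with mean $\bar v$, satisfies

$$\int|v-\bar v|^{3/2}d\nu\le Cd^C\int\|Dv\|^{3/2}d\nu.$$

**(F5)** Let $m$ be an isotropic log-concave density on $\mathbb R^d$. Its support contains $\mathbb B_c$, and $\sup m\le e^dm(0)$. Its one-dimensional marginal densities are at most $1$, and $m(|x|>u)\le Ce^{-cu/\sqrt d}$ [BGVV]. Every convex set has $m$-perimeter at most $Cd^2$ [Li].

**(F6)** A log-concave measure has a log-concave density on the affine hull of its support [Bo]. Two compactly supported probability measures in convex order admit a martingale coupling [St].

## 3. Near-extremal triples

Finite measures $(\alpha,\beta,\gamma)$ on $\mathbb R^d$ form a *triple* if

$$\gamma((1-t)A+tB)\ge\alpha(A)^{1-t}\beta(B)^t$$

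for all compact $A,B$. It is an *$\varepsilon$-triple* if $\alpha,\beta$ are probabilities and $\gamma(\mathbb R^d)\le1+t\varepsilon$. In that case we call $\beta$ *$\varepsilon$-good*.

Functions satisfying (1) form a *pointwise triple*. By the Prékopa–Leindler inequality, their measures form a triple. We may take all functions to be Borel.

**Lemma 5.**

(a) *Being an $\varepsilon$-triple is preserved by affine images and by convolution with a log-concave probability measure. It is also preserved by separate translations of $\alpha$ and $\beta$, with the corresponding translation of $\gamma$. Moreover, $(\alpha_\sigma,\beta_\sigma,\gamma_\sigma)$ is a pointwise triple.*

(b) *Let $\beta$ be absolutely continuous, $\ell\ne0$ linear, and $0<p<1$. Let $\alpha^+,\beta^+$ be the parts of $\alpha,\beta$ of mass $p$ on which $\ell$ is largest. Then $\alpha^+/p$ and $\beta^+/p$ are the first two members of an $(\varepsilon/p)$-triple.*

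*Proof.* (a) If $(u,v,w)$ satisfies (1), then

$$\int w\,d\gamma\ge\Big(\int u\,d\alpha\Big)^{1-t}\Big(\int v\,d\beta\Big)^t.$$

To see this, apply the one-dimensional Prékopa–Leindler inequality to $e^s\alpha(u>e^s)$, $e^s\beta(v>e^s)$ and $e^s\gamma(w>e^s)$. The convolution statements follow, and the others are immediate.

(b) Let $x_0,y_0$ be the cutting levels, and put $z_0=(1-t)x_0+ty_0$. The upper parts form a triple with $\gamma|_{\ell>z_0}$, and the lower parts form a triple with $\gamma|_{\ell<z_0}$. Thus $\gamma(\ell<z_0)\ge1-p$, and so $\gamma(\ell>z_0)\le p+t\varepsilon$. ∎

The next lemma is a continuous version of this Hadwiger–Ohmann cut.

**Lemma 6.** *Let $(\alpha,\beta,\gamma)$ be an absolutely continuous $\varepsilon$-triple. Let $W$ be convex on an open convex set carrying $\beta$. Put $\rho=(\nabla W)_\#\beta$, and disintegrate $\beta=\int\beta^\xi d\rho(\xi)$ along $\nabla W$. Then $\beta^\xi$ is $\varepsilon_\xi$-good, with $\int\varepsilon_\xi\,d\rho\le\varepsilon$. If $\beta$ is log-concave, so is almost every $\beta^\xi$.*

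*Proof.* Choose a convex $U$ with $(\nabla U)_\#\alpha=\rho$ [Mc1]. The pairs $((1-t)x+ty,\xi)$ with $\nabla U(x)=\nabla W(y)=\xi$ form a monotone set. Outside a Lebesgue null set of first coordinates, they therefore lie on the graph of a Borel map $\Xi$.

Disintegrate $\alpha$ along $\nabla U$ and $\gamma$ along $\Xi$. Discard a $\rho$-null set carrying the part of $\Xi_\#\gamma$ singular to $\rho$. We get measures $\alpha^\xi,\gamma^\xi$ with $\int\gamma^\xi(\mathbb R^d)d\rho\le1+t\varepsilon$. It suffices to show that almost every $(\alpha^\xi,\beta^\xi,\gamma^\xi)$ is a triple.

Fix finite unions $A,B$ of closed rational boxes, and rationals $a,b>0$. Let $E$ be a compact set on which $\alpha^\xi(A)\ge a$ and $\beta^\xi(B)\ge b$. By countability and regularity, it is enough to prove

$$\gamma\big(((1-t)A+tB)\cap\Xi^{-1}E\big)\ge a^{1-t}b^t\rho(E).\tag{2}$$

Put $\alpha'=\int_E\alpha^\xi(\cdot\,|A)\,d\rho\le\alpha/a$, and define $\beta'\le\beta/b$ similarly. Choose compact sets $A'\subset A$ and $B'\subset B$, of almost full $\alpha'$- and $\beta'$-measure, on which $\nabla U$ and $\nabla W$ are continuous with values in $E$.

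Approximate $\rho|_E$ by measures $\sum p_i\delta_{\xi_i}$. The Brenier maps from $\alpha'$ and $\beta'$ to these measures converge in measure to $\nabla U$ and $\nabla W$. Fix $\eta>0$. Let $A_i$ consist of the points of $A'$ that are sent to $\xi_i$ and satisfy $|\nabla U-\xi_i|\le\eta$. Define $B_i$ likewise.

The sets $(1-t)A_i+tB_i$ are pairwise separated by hyperplanes, with normals $\xi_i-\xi_j$. So their union has $\gamma$-measure at least

$$a^{1-t}b^t\sum_i\min\{\alpha'(A_i),\beta'(B_i)\}.$$

This union lies in the compact set

$$\{(1-t)x+ty:\ x\in A',\ y\in B',\ |\nabla U(x)-\nabla W(y)|\le2\eta\}.$$

Refine the approximation, then let $\eta\downarrow0$, and finally exhaust the measures by $A',B'$. This proves (2).

For the last assertion, apply the argument with $\alpha=\beta=\gamma$, $U=W$ and $\Xi=\nabla W$, for every rational $t$. ∎

For a pointwise $\varepsilon$-triple define

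$$\Lambda(x,y)=\frac{h((1-t)x+ty)}{f(x)^{1-t}g(y)^t}\ge1 .$$

Call a coupling $(X,Y)$ of $f,g$ *tight* if $\mathbb E\Lambda(X,Y)\le1+t\varepsilon$. We shall use

$$(1-t)\lambda^t+t\lambda^{t-1}\ge1+ct\min\{1,\log^2\lambda\}.\tag{3}$$

Indeed, the left side is at least $1+t(e^{-u}-1+u)$, where $u=(1-t)\log\lambda$.

**Lemma 7.**

(a) *For a pointwise $\varepsilon$-triple, the Brenier coupling $X=S(Y)$ is tight. The eigenvalues $\lambda_i$ of $DS(Y)$ satisfy $\mathbb E\sum_i\min\{1,\log^2\lambda_i\}\le C\varepsilon$.*

(b) *Let $(X_0,Y_0)$ be tight for $(f_\sigma,g_\sigma,h_\sigma)$. Given $(X_0,Y_0)$, let $Y$ have density $g(\cdot)\varphi_\sigma(Y_0-\cdot)/g_\sigma(Y_0)$. Then there is a function $X$ of $(X_0,Y_0,Y)$ such that $(X,Y)$ is tight for $(f,g,h)$ and*

$$\mathbb E|(X-Y)-(X_0-Y_0)|^2\le4\sigma^2\varepsilon .$$

(c) *If $\alpha,\beta$ in an $\varepsilon$-triple are centered and supported in $\mathbb B_R$, then $W_2^2(\alpha,\beta)\le CR^2\varepsilon$.*

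*Proof.* (a) This is McCann's argument [Mc2]. The map $(1-t)S+t\,\mathrm{id}$ is injective, and $g=f(S)\det DS$. Hence

$$\int h\ge\mathbb E\Big[\Lambda(X,Y)\prod_i\big((1-t)\lambda_i^t+t\lambda_i^{t-1}\big)\Big].$$

Now apply (3).

(b) We condition on a Gaussian observation, as in stochastic localization [El]. Given $(X_0,Y_0)$, send $Y$ by the Brenier map to the density $f(\cdot)\varphi_\sigma(X_0-\cdot)/f_\sigma(X_0)$. The resulting $X$ has density $f$. Apply the change of variables in (a) to $h(\cdot)\varphi_\sigma((1-t)X_0+tY_0-\cdot)$. This gives

$$\Lambda_\sigma(X_0,Y_0)\ge\mathbb E\Big[\Lambda(X,Y)\exp\Big(\frac{t(1-t)}{2\sigma^2}|(X-Y)-(X_0-Y_0)|^2\Big)\,\Big|\,X_0,Y_0\Big],$$

where $\Lambda_\sigma$ is the ratio for the smoothed triple. Take expectations.

(c) Put $\sigma_0=2R$. The Hessians of $-\log\alpha_{\sigma_0}$ and $-\log\beta_{\sigma_0}$ lie between $\frac34\sigma_0^{-2}I$ and $\sigma_0^{-2}I$. By (F1), the derivative of their Brenier map has eigenvalues in $[1/2,2]$. Part (a) and the Poincaré inequality give $\mathbb E|X_0-Y_0|^2\le CR^2\varepsilon$. Apply (b) to $(\alpha_\sigma,\beta_\sigma,\gamma_\sigma)$ with noise variance $\sigma_0^2-\sigma^2$, and let $\sigma\to0$. ∎

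Put $c_0=e^{-11}$.

**Lemma 8.** *Let $(\alpha,\beta,\gamma)$ be an $\varepsilon$-triple.*

(a) *Suppose $d=1$ and $\beta(I)\ge1-c_0$ for an interval $I$ of positive length. Then $\beta$ has mass at most $C\varepsilon$ outside the $Q^C|I|$-neighborhood of $I$. Also, $\alpha$ has mass at most $C\varepsilon$ outside some interval of length $Q^C|I|$.*

(b) *Suppose $\beta$ is absolutely continuous and $\varepsilon\le c/d$. Suppose each coordinate lies in an interval of length $C$ with $\beta$-probability at least $1-c_0$. One can remove mass at most $Cd\varepsilon$ from $\alpha$ and $\beta$, normalize, and translate, to obtain the first two members of a $2\varepsilon$-triple, both centered and supported in $\mathbb B_{Q^C}$. The retained part of $\beta$ is its restriction to a box.*

*Proof.* (a) Take $I=[0,1]$. We may assume $S_0:=\log(1/(20\varepsilon))\ge10$. Let $x(s)$ be the largest number with $\alpha([x(s),\infty))\ge e^{-s}$. Define $y(s)$ in the same way for $\beta$, and put $z=(1-t)x+ty$. Then $0\le y\le1$ on $[0.1,10]$.

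The triple inequality for left and right half-lines gives, respectively,

$$\gamma((z(s''),\infty))\le e^{-s''}+t\varepsilon,\qquad \gamma([(1-t)x(s)+ty(s'),\infty))\ge e^{-s-t(s'-s)}.$$

Comparing these, we obtain for $0<s,s'\le S_0$

$$z(s)+t(y(s')-y(s))\le z\big(s+t(s'-s+0.1)\big).\tag{4}$$

Let $2\le S\le S_0$. Iterate (4) with $s'=0.1$, starting at $s=S$. Each step multiplies $s-0.2$ by $1-t$, so we pass $S/4$ within $3/t$ steps. Hence

$$z(S)-z(S/4)\le3y(S).\tag{5}$$

If $1.2S\le S_0$, iterate (4) with $s'=1.2S$, starting at $S/4$ and stopping on passing $S/2$. This takes at least $1/(4t)$ steps and ends below $S$. So

$$y(1.2S)-y(S/2)\le4\big(z(S)-z(S/4)\big).$$

Thus $y(1.2S)\le13y(S)$, and $y(S_0)\le Q^C$. Summing (5) gives $x(S_0)-x(1/2)\le Q^C$, and $x(1/2)$ is at most every median of $\alpha$. The lower tails follow by reflection.

(b) Apply (a) to each coordinate. Remove the tails by $2d$ cuts as in Lemma 5(b), each of mass $C\varepsilon$. ∎

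The last lemma of this section undoes a convolution.

**Lemma 9.** *Let $\beta$ be an $\varepsilon$-good density on $\mathbb R^d$. Let $k$ be a product of $d$ log-concave probability densities supported in $[-u,u]$. For an integrable log-concave $G$ put $G^-(x)=\inf_{\|v\|_\infty\le u}G(x+v)$. Then*

$$\int(G^--\beta)_+\le\int(G-\beta*k)_++Cd\varepsilon .$$

*Proof. Step 1: dimension one.* Consider a pointwise $\varepsilon$-triple on $\mathbb R$, with $f,g$ continuous and vanishing at infinity. We match level sets by mass, as in [FHT2, MR].

Let $s(p)$ and $s'(p)$ be the quantile functions of the densities $e^s|\{f>e^s\}|$ and $e^s|\{g>e^s\}|$. Put $A=\{f>e^{s(p)}\}$ and $B=\{g>e^{s'(p)}\}$. A change of variables and the arithmetic–geometric mean inequality give

$$1+t\varepsilon\ge\int_0^1\frac{|(1-t)A+tB|}{|A|^{1-t}|B|^t}\,dp .$$

The integrand is at least $1+ct\min\{1,\operatorname{diam}B/|B|-1\}$. This follows from (F2) when $|A|/|B|\in[1/2,2]$, and from (3) otherwise. Writing $B_a=\{g>a\}$, we get

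$$\int_0^\infty\min\{|B_a|,\ \operatorname{diam}B_a-|B_a|\}\,da\le C\varepsilon .$$

Let $I_a$ be the union of the intervals $\operatorname{conv}B_{a'}$ over those $a'\ge a$ with $\operatorname{diam}B_{a'}\le2|B_{a'}|$. The $I_a$ are nested intervals, and $|I_a\triangle B_a|$ is at most three times the last integrand. So $g$ is within $C\varepsilon$ in $L^1$ of the unimodal function $\int1_{I_a}da$.

*Step 2: parallel lines.* Fix a direction $e$. Take a tight coupling of the marginals of $\alpha_\sigma,\beta_\sigma$ on $e^\perp$. The normalized restrictions to paired lines form pointwise $\varepsilon'$-triples, with $\mathbb E\varepsilon'\le\varepsilon$. Apply Step 1 and let $\sigma\to0$. It follows that $\beta$ is within $C\varepsilon$ in $L^1$ of a function that is unimodal on each line parallel to $e$.

*Step 3.* Let $q$ be unimodal on $\mathbb R$. We have

$$\{q*k>a\}\subset\{q>a\}+[-u,u],\qquad \{G^->a\}+[-u,u]\subset\{G>a\}.$$

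Move the parts of $\{G^->a\}\setminus\{q>a\}$ on either side of the interval $\{q>a\}$ outwards by $u$. They land in $\{G>a\}\setminus\{q*k>a\}$. Integration in $a$ gives

$$\int(G^--q)_+\le\int(G-q*k)_+.$$

Apply this one coordinate at a time. Each partial convolution of $\beta$ is $\varepsilon$-good, and each partial infimum of $G$ is log-concave. By Step 2, each coordinate adds an error of at most $C\varepsilon$. ∎

## 4. Log-concavity after smoothing

**Proposition 10.** *Let $(\alpha,\beta,\gamma)$ be an $\varepsilon$-triple, with $\alpha,\beta$ centered and supported in $\mathbb B_R$. Let $R\ge Q$ and $0<\sigma\le1/Q$, and write $P=(R/\sigma)^C$. There are a compact set $\Omega'\subset\mathbb B_{2R}$ and a $P$-Lipschitz convex function $W$ such that*

$$\beta_\sigma(\Omega'^c)\le P\varepsilon,\qquad |W+\log\beta_\sigma|\le1\ \text{ on }\Omega'.$$

*Proof.* Write $f=\alpha_\sigma=e^{-a}$, $g=\beta_\sigma=e^{-b}$ and $h=\gamma_\sigma$. Put $M=C(R/\sigma^2)^3$. For any nonzero measure $\nu$ on $\mathbb B_R$, the function $\log\nu_\sigma$ is $M$-Lipschitz on $\mathbb B_{10R}$, and its third derivative has norm at most $M$. Set

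$$\kappa=M^{-1},\qquad r_0=M^{-3},\qquad\vartheta=M^{-8}.$$

*Step 1: comparison of $f,g,h$.* Let $(X^*,Y^*)$ be a $W_2$-optimal coupling of $\alpha,\beta$, and put

$$\psi(x)=\mathbb E\big[\min\{1,M|X^*-Y^*|\}\,\big(\varphi_\sigma(x-X^*)+\varphi_\sigma(x-Y^*)\big)\big].$$

Then $|f-g|\le\psi$ on $\mathbb B_{10R}$. By Cauchy–Schwarz and Lemma 7(c), $\int\psi^2/(f+g)\le P\varepsilon$. Therefore the complement of

$$\Omega^*=\{x\in\mathbb B_{2R}:\psi(x)\le\vartheta(f+g)(x)\}$$

has $(f+g)$-measure at most $P\varepsilon$. The Lipschitz bounds on $\log\psi$, $a$ and $b$ show that $|a-b|\le C\vartheta$ within distance $r_0$ of $\Omega^*$.

We also have $\int(\sqrt f-\sqrt g)^2\le P\varepsilon$, so $\int f^{1-t}g^t\ge1-P\varepsilon$. Since $h\ge f^{1-t}g^t$, every Borel set $E$ satisfies

$$h(E)\le f(E)+g(E)+P\varepsilon.\tag{6}$$

The Brenier coupling of $f,g$ has $\mathbb E|X-Y|^2\le P\varepsilon$ and $\mathbb E\log\Lambda\le t\varepsilon$. By Markov's inequality, there is a compact $\Omega_0\subset\Omega^*$ with $(f+g)(\Omega_0^c)\le P\varepsilon$ such that every $z\in\Omega_0$ has a partner $y_z$ with

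$$|z-y_z|\le\vartheta/M,\qquad\log\Lambda(z,y_z)\le t\vartheta .$$

*Step 2: approximate convexity.* Let $z\in\Omega_0$, let $y$ be within $r_0$ of $\Omega_0$, and define $x$ by $z=(1-t)x+ty$. Put $x'=x+\frac t{1-t}(y_z-z)$. Then $(1-t)x'+ty=(1-t)z+ty_z$, so (1) gives

$$(1-t)a(z)+tb(y_z)\le(1-t)a(x')+tb(y)+t\vartheta .$$

Here $|a(x')-a(x)|\le2t\vartheta$. Hence

$$a(z)\le(1-t)a(x)+ta(y)+Ct\vartheta.\tag{7}$$

Take $|y-z|=r_0$ and apply Taylor's formula. This gives $D^2a(z)\ge-C(\vartheta/r_0^2+Mr_0)I$. So $D^2a\ge-\kappa I$ within distance $r_0$ of $\Omega_0$.

Put $V_j=a+(j+1)\kappa|x|^2$ and $r_j=1.05^jr_0$. Then $D^2V_j\ge\kappa I$ on that neighborhood. If $x,y$ and $z=(1-t)x+ty$ lie in $\Omega_0$, and $|x-y|\ge r_0$, the quadratic term absorbs the error in (7). For such points,

$$c_{V_j}(x,z)\le t\,c_{V_j}(x,y).\tag{8}$$

*Step 3: induction on scales.* We construct compact sets $\Omega_0\supset\Omega_1\supset\cdots$ such that

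$$c_{V_j}(x,y)\ge0\quad\text{for }x,y\in\Omega_j\text{ with }|x-y|\le r_j,\tag{9}$$

$$f(\Omega_{j+1}^c)\le Cf(\Omega_j^c)+P\varepsilon.\tag{10}$$

Step 2 gives (9) for $j=0$. Assume it for $j$, and write $V=V_{j+1}$. Define

$$\Phi(x,y)=-c_V(x,y)-\Theta(y-x),\qquad\Theta(v)=A\,(|v|^2-r_{j+1}^2)_+^4 .$$

Choose $A$ so large that, on $\Omega_j\times\Omega_j$, $\Phi>0$ implies $|x-y|\le1.1r_j$.

Let $\pi$ maximize $\int\Phi_+d\pi$ among couplings of $f1_{\Omega_j}$ with itself. By duality there are continuous $u,v$ with $u(x)+v(y)\ge\Phi_+(x,y)$, with equality on $\Gamma=\operatorname{supp}\pi$. Thus, for $(x,y),(x',y')\in\Gamma$,

$$\Phi_+(x,y')+\Phi_+(x',y)\le\Phi_+(x,y)+\Phi_+(x',y').\tag{11}$$

Let $\Omega_{j+1}$ be the intersection of the two projections of $\Gamma\cap\{\Phi\le0\}$. By (11), $\Phi\le0$ on $\Omega_{j+1}\times\Omega_{j+1}$. This gives (9) for $j+1$.

Put $\Gamma_+=\Gamma\cap\{\Phi>0\}$. Then $f(\Omega_j\setminus\Omega_{j+1})\le2\pi(\Gamma_+)$. By (6), and since $g\le2f$ on $\Omega_0$, estimate (10) will follow from

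$$\pi(\Gamma_+)\le4h(\Omega_j^c).\tag{12}$$

We prove (12) by studying $z=(1-t)x+ty$ on $\Gamma_+$.

*(i) The point $z$ lies outside $\Omega_j$.* On $\Gamma_+$ we have $c_{V_j}(x,y)<0$, so $|x-y|>r_j$. If $z\in\Omega_j$, then (8) gives $c_{V_j}(x,z)<0$. Since $|x-z|\le0.55r_j$, this contradicts (9).

*(ii) Each $z$ has at most two preimages.* Suppose that distinct pairs $(x,y),(x',y')\in\Gamma_+$ give the same $z$. Put $w=y-x$ and $w'=y'-x'$. Then

$$y'-x=tw+(1-t)w',\qquad y-x'=(1-t)w+tw'.$$

By (11) and the convexity of $\Theta$, we get $(\nabla V(x)-\nabla V(x'))\cdot(y-y')\ge0$. But $y-y'$ is a negative multiple of $x-x'$. Therefore

$$(\nabla V_j(x)-\nabla V_j(x'))\cdot(x-x')\le-2\kappa|x-x'|^2<0 .$$

By (9), $|x-x'|>r_j$. A Euclidean ball of radius $0.55r_j$ cannot contain three points at mutual distances greater than $r_j$, because $0.55\sqrt3<1$.

*(iii) The Jacobian.* Extend $u$ by $u(x)=\max_{y\in\Omega_j}(\Phi_+(x,y)-v(y))$. This function is locally semiconvex, hence twice differentiable almost everywhere. If $(x,y)\in\Gamma_+$, then $u-\Phi(\cdot,y)$ has a minimum at $x$. At points of twice differentiability,

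$$\nabla u(x)=D^2V(x)(y-x)+\nabla\Theta(y-x),\qquad D^2u\ge D^2_{xx}\Phi .$$

The first equation determines $y=T(x)$, since its right side is strongly monotone in $y$. Differentiating it gives

$$(D^2V+D^2\Theta)\,DT=D^2u-D^2_{xx}\Phi.$$

So $DT$ has nonnegative real eigenvalues, and $\det((1-t)I+tDT)\ge(\det DT)^t$.

Let $p\le f$ be the first marginal density of $\pi|_{\Gamma_+}$. The area formula gives $p\le f(T)\det DT$ almost everywhere on the domain of $T$. Use (i), (ii), (1), and $g\ge f/2$ on $\Omega_0$. Integrating over that domain,

$$2h(\Omega_j^c)\ge\int h(z)\det((1-t)I+tDT)\ge\frac12\int f^{1-t}\big(f(T)\det DT\big)^t\ge\frac12\int p .$$

This is (12).

*Step 4.* For some $J\le C\log M$ we have $r_J\ge4R$. By (10), $\Omega'=\Omega_J$ satisfies $g(\Omega'^c)\le C^JP\varepsilon$, which is again of the form $P\varepsilon$.

Let $W$ be the supremum of the tangent planes of $V_J$ at points of $\Omega'$, taking $W=0$ if $\Omega'$ is empty. By (9), $W=V_J$ on $\Omega'$. On that set, $|V_J-b|\le C\vartheta+4(J+1)\kappa R^2\le1$. ∎

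## 5. Convexity at polynomial resolution

**Proposition 11.** *There are absolute constants $C_0,C_1$ with the following property. Let $\beta=H1_B$ be an $\varepsilon$-good density on $\mathbb R^d$, where $H$ is log-concave and $B$ is Borel. Suppose $\eta\le Q^{-C_1}$ and $\varepsilon\le(\eta/Q)^{C_0}$, and write $P=(Q/\eta)^C$. There are a convex body $K$ and an interior point $o$ such that, with $K_\theta=o+\theta(K-o)$:*

1. *$\beta(K^c)\le P\varepsilon$;*
2. *$H(K_{1-\eta}\setminus B)\le P\varepsilon$;*
3. *$\beta(K_{1-3\eta}^c)\le Q^C\eta$;*
4. *$K-K\subset Q^C(K-o)$, and $\log H$ is finite with oscillation at most $P$ on $\operatorname{int}K$.*

*Proof.* We choose $C_0$ last, so that every error $P\varepsilon$ below is at most $\eta$.

*Step 1: position.* The statement is affinely invariant. For a linear functional $\ell$, let $\operatorname{wd}(\ell)$ be the infimum of the lengths of intervals containing $\ell$ with $\beta$-probability at least $1-c_0$. By absolute continuity, the set $\{\operatorname{wd}<1\}$ is bounded. Choose as coordinates $d$ functionals from this set whose absolute determinant exceeds half the supremum.

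By Cramer's rule, every functional in the set has coefficients at most $2$ in absolute value. So every slab of mass at least $1-c_0$ has width at least $1/(2\sqrt d)$.

Apply Lemma 8(b), absorbing the box and the normalization into $H$. We may now assume that $\alpha,\beta$ are centered and supported in $\mathbb B_R$, with $R=Q^C$. By John's theorem, every convex set of $\beta$-mass at least $1-c_0/2$ contains a ball of radius $\varrho=Q^{-2}$.

*Step 2: a log-concave approximation.* Put $T=Q^3$, $\sigma=(\eta/Q)^{C_2}$ and $\varsigma=Q^2\sigma$, where $C_2$ is large. Let $g=\beta_\sigma$, so that $g\le e^T$. Let $k$ be $\varphi_\sigma$ conditioned on the cube $[-Q\sigma,Q\sigma]^d\subset\mathbb B_\varsigma$. Then $\|g-\beta*k\|_1\le\varepsilon$.

Take $W,\Omega'$ from Proposition 10, and put $G=\exp(-\max\{W,-T\})$. The function $w=\log(G/g)$ is $P$-Lipschitz on $\mathbb B_{2R}$, and $|w|\le1$ on $\Omega'$. Within this ball, $G(w\le2)\ge1/3$ and $G(2<w<3)\le P\varepsilon$. By (F3), $G(w\ge3)\le P\varepsilon$. Therefore

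$$G(\mathbb B_{2R})\le C,\qquad\int_{\mathbb B_{2R}}(e^{-3}G-\beta*k)_+\le P\varepsilon.\tag{13}$$

*Step 3: the body.* Let $K'=\mathbb B_{2R}\cap\{G\ge e^{-T}\}$. Let $K$ be the closure of

$$(K'+\mathbb B_\varsigma)\cap\mathbb B_R\cap\{H\ge e^{-T}\}.$$

Since $e^{-T}|\mathbb B_{2R}|\le\varepsilon$, we have $(\beta*k)(K'^c)\le P\varepsilon$, and assertion 1 follows. Thus $K$ contains a ball $o+\mathbb B_\varrho$. This gives the inclusion in assertion 4.

Assume $\varsigma\le\eta\varrho/8$. Cancellation of convex summands gives $K_{1-\eta/4}+\mathbb B_{\eta\varrho/8}\subset K'$. Hence $\log G$ is $CT/(\eta\varrho)$-Lipschitz on $K_{1-\eta/4}$.

Also $G(o)\ge e^{-T}$, so $G(o+\theta(x-o))\ge e^{-2T(1-\theta)}G(x)$ for $0\le\theta\le1$. It follows that

$$G(K_{1+\eta}\setminus K_{1-4\eta})\le CT\eta,\qquad G(K_{1-4\eta})\ge1/4 .$$

The $\varsigma$-neighborhood of $K\setminus K_{1-3\eta}$ lies in this shell, and $g\le eG$ on $\Omega'$. This proves assertion 3.

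For $C_2$ large, Lemma 9 and (13) give

$$\int_{K_{1-\eta/2}}(e^{-4}G-\beta)_+\le P\varepsilon,\qquad\text{and hence}\quad G(K_{1-\eta/2}\setminus B)\le P\varepsilon.\tag{14}$$

*Step 4: replacing $G$ by $H$.* By (14), $|K_{1-\eta}\cap B|\ge e^{-T}/5$. So $H\le5e^T$ at some point of $K_{1-\eta}$. On $\operatorname{int}K$, the function $\log H$ is concave and at least $-T$. It is therefore at most $CTR/(\eta\varrho)$ there. This completes assertion 4.

It also bounds the Lipschitz constant of $\log H$ on $K_{1-\eta/2}$, independently of $\sigma$. Fix $C_2$ so that $\log G$ and $\log H$ each vary by at most $1/2$ over distance $\varsigma$ in that set.

Put $w'=\log(H/G)$ and $E=K_{1-\eta}\cap\{10<w'<11\}$. On $E$ we have $H*k\ge H/2$, and on $E\cap\Omega'$ we have $g\le H/4$. Hence, on $E$,

$$H/4\le|\beta*k-g|+g1_{\Omega'^c}+(H1_{B^c})*k .$$

Integrate, using (14) and the bound $H\le e^{12}G$ on $E+\mathbb B_\varsigma$. This gives $H(E)\le P\varepsilon$.

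Finally, $G(B\cap\{w'>10\})\le e^{-10}$, so $G(K_{1-\eta}\cap\{w'\le10\})\ge1/6$. Since $H\ge\beta$, (14) shows that this set has $H$-measure at least $c$. Applying (F3) to $H1_{K_{1-\eta}}$ gives $H(K_{1-\eta}\cap\{w'\ge11\})\le P\varepsilon$. Together with (14), this proves assertion 2. ∎

We record one consequence:

$$\|\beta-\beta(\cdot+v)\|_1\le1\quad\Longrightarrow\quad o+[0,Q^{-C}]\,v\subset K.\tag{15}$$

Indeed, $K$ and $K+v$ intersect by assertion 1, and assertion 4 then applies.

## 6. Proof of Theorem 2

The *lift* of a function $g$ on $\mathbb R^n$ is

$$\tilde g(x,s)=e^s1_{\{e^s<g(x)\}}.$$

Lifting preserves integrals, $L^1$ distances, log-concavity and condition (1).

### 6.1. The estimate on one face

**Lemma 12.** *Let $m$ be a compactly supported isotropic log-concave probability on $\mathbb R^k$, and put $d=k+1$. Let $W$ be affine and nonnegative on its support. Suppose $0\le r\le e^W$ and $1\le L\le Q^C$, and put $\omega=\min\{1,L/W\}$. Assume:*

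(a) *$\int\chi\,\omega r\,dm\ge\int\chi\,dm$ for every convex Lipschitz $\chi$;*

(b) *the normalized restriction of $H=m(x)e^s$ to $B=\{e^s<r(x)\}$ is $\varepsilon$-good;*

(c) *$\int_{W>L}W\,dm\le\varepsilon$.*

*Then $\int|r-1|\,dm\le Q^C\varepsilon$.*

*Proof.* Integrals are with respect to $m$ unless another variable is indicated. Equality holds in (a) for affine $\chi$. Put

$$\Delta=\int(1-\omega r)_+=\int(\omega r-1)_+\le1 .$$

Then $\int W(\omega r-1)_+=\int W(1-\omega r)_+\le L\Delta+\varepsilon$. Since $W\omega=L$ on $\{W>L\}$, we get $\int_{W>L}r\le\Delta+2\varepsilon$. Consequently

$$\int(r-1)_+\le2\Delta+2\varepsilon,\qquad\Delta-\varepsilon\le\int(1-r)_+\le\Delta.\tag{16}$$

It suffices to bound $\Delta$. Suppose that $\Delta\ge Q^{C_*}\varepsilon$, where $C_*$ is a large constant chosen last. In particular, $k\ge1$ and $\int(r-1)_+\le3\Delta$.

*Two preliminary bounds.* If $0\le\psi\le r$, then

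$$\int(1+|x|)\,\omega\psi\le Q^C\int\psi+\varepsilon.\tag{17}$$

Indeed, where $|x|\le Q^4(1+W)$ we have $(1+|x|)\omega\le Q^C$. Elsewhere $|x|\ge Q^4$ and $r\le e^{|x|/Q^4}$, and the tail bound in (F5) applies.

For $\lambda\in[\Delta/4,1/2]$, let $\beta^{(\lambda)}$ be the normalized restriction of $H$ to $B\cap\{e^s>1-\lambda\}$. Its mass before normalization is

$$M_\lambda=\int(r-1+\lambda)_+\in[\lambda,13\lambda].$$

By Lemma 5(b), $\beta^{(\lambda)}$ is $(4\varepsilon/M_\lambda)$-good.

Suppose $\Delta\le Q^{-C_3}$, with $C_3$ large, and take $\lambda=3\Delta/c_0$. The $s$-marginal of $\beta^{(\lambda)}$ gives mass at least $1-c_0$ to $[\log(1-\lambda),0]$. Lemma 8(a) therefore yields

$$\int(r-1-Q^C\Delta)_+\le C\varepsilon\qquad\text{if }\Delta\le Q^{-C_3}.\tag{18}$$

*The main estimate.* Let $\eta$ be a fixed negative power of $Q$, chosen below. Write $P=(Q/\eta)^C$; factors written $Q^C$ do not depend on $\eta$. We claim that

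$$\lambda\,m(r\le1-\lambda)\le Q^C\eta\Delta+P\varepsilon\qquad\text{for }\Delta/4\le\lambda\le1/2.\tag{19}$$

Apply Proposition 11 to $\beta^{(\lambda)}$, with reference function $H1_{\{e^s>1-\lambda\}}/M_\lambda$. Let $D$ be the projection of $K$ to $\mathbb R^k$. Let $N$ be its gauge about the projection of $o$, so that $\{N\le\theta\}$ is the projection of $K_\theta$. Put $E=\{N>1-3\eta\}$. Assertions 1 and 3 give

$$\int_{D^c}(r-1+\lambda)_+\le P\varepsilon,\qquad\int_E(r-1+\lambda)_+\le Q^C\eta\lambda.\tag{20}$$

It follows that

$$\int_E(r-1)_+\le Q^C\eta\Delta+C\varepsilon.\tag{21}$$

This is immediate if $\Delta>Q^{-C_3}$. Otherwise (20) gives $m(E\cap\{r>1\})\le Q^C\eta$, and we use (18).

The function $s\mapsto e^s1_{\{1-\lambda<e^s<r\}}$ has total variation at most $2r$. Since $\int r\le4$, a vertical translation by $\lambda/8$ changes $\beta^{(\lambda)}$ by at most $1$ in $L^1$. By (15), $K_{1-\eta}$ contains a vertical segment of length $Q^{-C}\eta\lambda$ over every point of $\{N\le1-2\eta\}$. If $r\le1-\lambda$ at that point, the segment misses $B$. Assertion 2 gives

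$$\lambda\,m(r\le1-\lambda,\ N\le1-2\eta)\le P\varepsilon.\tag{22}$$

*Case 1: $m(D)\ge1/4$.* By (F5), $D-D\supset\mathbb B_{1/4}$. So $N$ is $Q^C$-Lipschitz by assertion 4. Also, $D$ meets $\mathbb B_{3\sqrt k}$.

Thus the convex function $\chi=(N-1+3\eta)_+$ is at most $Q^C(1+|x|)$. It vanishes off $E$, is at most $3\eta$ on $D$, and is at least $\eta$ on $\{N>1-2\eta\}$. By (a), (17) and (20),

$$\eta\lambda\,m(r\le1-\lambda,\ N>1-2\eta)\le\int\chi(1-\omega r)_+\le\int\chi\omega(r-1)_+\le3\eta\int_E(r-1)_++P\varepsilon .$$

Now (21) and (22) give (19).

*Case 2: $m(D)<1/4$.* Take $\chi=\operatorname{dist}(\cdot,D)$. Jensen's inequality and the perimeter bound in (F5) give $\int\chi\ge\max\{\chi(0),c/k^2\}$. We have $\omega r-1\le\omega(r-1+\lambda)_+-\lambda$. So (a), (17) and (20) give

$$\lambda\int\chi\le\int_{D^c}\chi\,\omega(r-1+\lambda)_+\le P\varepsilon(1+\chi(0)).$$

Hence $\lambda\le P\varepsilon$, and (19) holds again.

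*Conclusion.* By (16) and (19),

$$\Delta-\varepsilon\le\int_0^1m(r\le1-\lambda)\,d\lambda\le\frac\Delta4+(Q^C\eta\Delta+P\varepsilon)\Big(1+\log\frac2\Delta\Big).$$

The last factor is at most $2Q$. Choose $\eta=Q^{-C'}$ so that the term containing $\eta\Delta$ is at most $\Delta/4$. Then $\Delta\le P\varepsilon$, which is a contradiction if $C_*$ is large. ∎

### 6.2. Projection and disintegration

Put $\varepsilon=\delta/t$ and $Q=Q_0+n+1+\log(1/\varepsilon)$. We may assume $\varepsilon\le Q^{-C}$ for a large $C$.

*Reduction.* Apply Proposition 11 to $\tilde g$, with $H=e^s$ and $\eta=Q^{-C_1}$. Let $D$ be the projection of $K$ to $\mathbb R^n$, and let $s_1=\max_Ks$. Assertions 2 and 4 give $e^{s_1}|K|\le e^{Q^C}$. By (15), $K$ has a vertical chord of length $Q^{-C}$, so $|D|\le Q^C|K|$.

By assertion 1, replacing $g$ with $\min\{g,e^{s_1}\}1_D$ removes mass $p\le Q^C\varepsilon$. Renormalizing multiplies $h$ by $(1-p)^{-t}$, so we obtain a $Q^C\varepsilon$-triple. Enlarge $\varepsilon$ accordingly and dilate $\mathbb R^n$. We may then assume that

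$$g\le1,\qquad U:=\operatorname{int}\operatorname{conv}\operatorname{supp}(g\,dx)\ \text{is bounded},\qquad|U|\le e^{Q^C}.$$

Choose $L=Q^C$ with $|U|Le^{-L}\le\varepsilon$.

*Projection.* We use a modification of the log-concave maximum likelihood projection. The convex-order property of the usual projection appears in [DSS]; the modification limits the influence of outliers. Let $\Psi(w)=w$ for $w\le L$, and $\Psi(w)=L+L\log(w/L)$ for $w\ge L$. Minimize

$$\int_U\big(\Psi(W)g+e^{-W}\big)$$

over convex functions $W$ on $U$.

A minimizer exists. Since $g\le1$, replacing $W$ by $W_+$ does not increase the functional. For fixed $x\in U$, the $g$-masses of half-spaces through $x$ are bounded below by a positive number. On one such half-space, $W\ge W(x)$. So a nonnegative minimizing sequence is pointwise bounded. A subsequence converges locally uniformly, and by Fatou's lemma its limit $W\ge0$ is a minimizer.

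Put $F=e^{-W}1_U$ and $\omega=\Psi'(W)=\min\{1,L/W\}$. Vary $W$ to $W+\theta\chi$ with $\theta\downarrow0$, and to $(1\pm\theta)W$. This gives

$$\int\chi\,\omega g\ge\int\chi F\quad\text{for convex Lipschitz }\chi,\qquad\int W\omega g=\int WF .$$

In particular, $F$ and $\omega g$ have equal mass. By (F6), their normalizations admit a coupling $(X,Y)$ with $\mathbb E[Y|X]=X$. Then

$$\mathbb E\,c_W(X,Y)=\mathbb EW(Y)-\mathbb EW(X)=0 .$$

Thus $\nabla W(X)\in\partial W(Y)$ almost surely. Since $Y$ has a density, $\nabla W(X)=\nabla W(Y)$ almost surely.

*Disintegration.* Write $F\,dx=\int m^\xi d\rho(\xi)$ along $\nabla W$, where the $m^\xi$ are probabilities and $\rho$ has mass at most $1$. Put $r=ge^W\le e^W$.

By Lemma 6, $m^\xi$ is log-concave, and $W$ agrees $m^\xi$-almost everywhere with an affine function. Put $m^\xi$ in isotropic position in its affine hull. We check the hypotheses of Lemma 12.

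* Conditioning the martingale on $\nabla W=\xi$ gives (a).
* Apply Lemma 6 to the lifted triple and the convex function $(x,s)\mapsto W(x)$. On each fibre make the affine substitution $s\mapsto s+W(x)$. The conditional measure of $\tilde g$ becomes the measure in (b). It is $\varepsilon_\xi$-good, and $\int\varepsilon_\xi\,d\rho\le\varepsilon$ because $\rho\le(\nabla W)_\#(g\,dx)$.
* The numbers $\zeta_\xi=\int_{W>L}W\,dm^\xi$ satisfy $\int\zeta_\xi\,d\rho\le|U|Le^{-L}\le\varepsilon$.

Apply Lemma 12 with parameter $\varepsilon+\varepsilon_\xi+\zeta_\xi$ and the same $Q$. Integration gives

$$\|g-F\|_1=\iint|r-1|\,dm^\xi d\rho(\xi)\le Q^C\varepsilon .$$

Normalizing $F$ proves Theorem 2. ∎

## 7. Proof of Theorem 1

Put $\varepsilon=\delta/t$ and $d=n+1$. We may assume $\varepsilon\le cn^{-C}$. Then every error $Q^C\varepsilon$ below is at most $\varepsilon_1:=\varepsilon^{0.9}$. In this section, $\lesssim$ hides factors $Cd^C$ and no logarithms.

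Take $G$ from Theorem 2 and lift $f,g,h,G$. Choose affine coordinates on $\mathbb R^d$ in which $\tilde G$ is isotropic. Then $\tilde G$ is proportional to $e^{s(y)}1_K(y)$, where $K$ is convex and the affine function $s$ is the original vertical coordinate. By (F5), $K\supset\mathbb B_c$ and $|\nabla s|\le Cd$.

**Step 1: a coupling at scale one.** Let $f_1,g_1,G_1$ be the convolutions of $\tilde f,\tilde g,\tilde G$ with $\varphi_1$. Use Lemmas 8(b) and 7(c), and the convexity of squared Hellinger distance. After a translation of $\tilde f$, they give

$$\int(\sqrt{f_1}-\sqrt{G_1})^2+\int(\sqrt{g_1}-\sqrt{G_1})^2\le\varepsilon_1 .$$

Let $X_0=S(Y_0)$ be the Brenier coupling of $f_1,g_1$. Put

$$p=\sqrt{G_1/f_1}\,(X_0),\qquad q=\sqrt{G_1/g_1}\,(Y_0),\qquad E=\{p,q\in[1/2,2]\}.$$

Both $\mathbb E(p-1)^2$ and $1-\mathbb Ep$ are at most $\varepsilon_1$, and likewise for $q$. Hence $\mathbb P(E^c)\le C\varepsilon_1$. Write $pq=p+q-1+(p-1)(q-1)$. Cauchy–Schwarz then gives $\mathbb E[pq1_E]\ge1-C\varepsilon_1$.

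Let $w(y)=(y+S(y))/2$. By monotonicity, $(S(y)-y)/2=v(w(y))$ for a $1$-Lipschitz map $v$, which we extend to $\mathbb R^d$. Almost everywhere, $Dv(w)=(DS-I)(DS+I)^{-1}$.

Log-concavity of $G_1$ and $\det Dw\ge\sqrt{\det DS}$ give $G_1(w)\det Dw\ge pq\,g_1$. Thus $w_\#(pq1_Eg_1)$ is a submeasure of $G_1$, of mass at least $1-C\varepsilon_1$. By Lemma 7(a),

$$\int\|Dv\|^{3/2}G_1\le C\varepsilon^{3/4}+C\varepsilon_1.$$

Apply (F4), and translate $\tilde f$ and $X_0$ by $-2\int vG_1$. We obtain a tight coupling with

$$\mathbb E\min\{1,|X_0-Y_0|\}^{3/2}\lesssim\varepsilon^{3/4}.\tag{23}$$

**Step 2: refinement.** Let $\sigma_j=2^{-j}$, and choose $J$ with $\varepsilon/2<\sigma_J\le\varepsilon$. Let $Y\sim\tilde g$, and let $Z$ be an independent Brownian motion. Put $Y_j=Y+Z(\sigma_j^2)$ for $0\le j\le J$, and $Y_{J+1}=Y$.

Start from $X_0$ and apply Lemma 7(b) successively along this Markov chain. We get tight couplings $(X_j,Y_j)$, with $X_j$ measurable with respect to $\mathcal F_j=\sigma(Y_0,\dots,Y_j)$. The variable $X=X_{J+1}$ has the translated density $\tilde f$.

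Put $\Delta_0=X_0-Y_0$ and $\Delta_j=(X_j-Y_j)-(X_{j-1}-Y_{j-1})$. Then

$$X-Y=\sum_{j=0}^{J+1}\Delta_j,\qquad\mathbb E|\Delta_j|^2\le C\sigma_j^2\varepsilon\quad(j\ge1).\tag{24}$$

**Step 3: $X$ rarely leaves $K$.** We show that

$$\mathbb P(X\notin K)\lesssim\sqrt\varepsilon.\tag{25}$$

Let $\mathbb P'$ be the law of $(Y,Z)$ when $Y\sim\tilde G$. It is within $\varepsilon_1$ of $\mathbb P$ in total variation. Under $\mathbb P'$, define the $X_j$ by the same Borel functions.

Let $D=-\log\|Y\|_K$, where $\|\cdot\|_K$ is the gauge of $K$. Dilation and (F5) give $\mathbb P'(D\le u)\le Cdu$.

Put $r_j=C(j+1)^2|\Delta_j|$. If $Y\in K$ and $X\notin K$, then $\min\{1,D\}\le r_j$ for some $j$, because $K\supset\mathbb B_c$. By (23) and (24),

$$\sum_{j=0}^{J+1}\mathbb P(r_j\ge\sigma_j)\lesssim\varepsilon^{3/4}+J^5\varepsilon\lesssim\sqrt\varepsilon .$$

Set $\hat r_j=r_j1_{\{r_j<\sigma_j\}}$. It remains to bound $\sum_j\mathbb P'(D\le\hat r_j)$. The term $j=J+1$ is at most $Cd\varepsilon$.

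Let $j\le J$. Under $\mathbb P'$, the conditional density of $Y$ given $\mathcal F_j$ is

$$q_j(y)\propto\exp\big(s(y)-|y-Y_j|^2/(2\sigma_j^2)\big)1_K(y).$$

In polar coordinates with respect to $K$, the density of $D$ along the ray through $y\in\partial K$ is proportional to $e^{-d\tau}q_j(e^{-\tau}y)$. Its supremum over $0<\tau<\sigma_j$ is at most its average plus its total variation. Integrating over rays gives

$$\mathbb P'(D\le\hat r_j\mid\mathcal F_j)\le\hat r_jp_j,\qquad p_j=\mathbb E'[A_j1_{\{D\le\sigma_j\}}\mid\mathcal F_j],$$

where

$$A_j=\sigma_j^{-1}+d+|Y|\big(|\nabla s|+|Y-Y_j|/\sigma_j^2\big).$$

We have $\|A_j\|_{L^6(\mathbb P')}\lesssim\sigma_j^{-1}$. By Hölder's inequality,

$$\|p_j\|_{L^6(\mathbb P')}\lesssim\sigma_j^{-1},\qquad\|p_j\|_{L^2(\mathbb P')}\lesssim\sigma_j^{-2/3}.$$

Split $\mathbb P'$ into $\mathbb P\wedge\mathbb P'$ and a remainder of mass at most $\varepsilon_1$. For $1\le j\le J$,

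$$\mathbb E'[\hat r_jp_j]\le\|\hat r_j\|_{L^2(\mathbb P)}\|p_j\|_{L^2(\mathbb P')}+\sigma_j\|p_j\|_{L^6(\mathbb P')}\,\varepsilon_1^{5/6}\lesssim j^2\sigma_j^{1/3}\sqrt\varepsilon+\varepsilon^{3/4}.$$

For $j=0$, use (23) and the exponents $3/2$ and $3$ to get a bound $\lesssim\sqrt\varepsilon$. Summing over $j$ proves (25).

**Step 4: the vertical translation.** In the original coordinates, let $(a,\theta)\in\mathbb R^n\times\mathbb R$ be such that $X+(a,\theta)$ has the untranslated density $\tilde f$. Then (25) says

$$\int\big(f(x+a)-e^\theta G(x)\big)_+dx\lesssim\sqrt\varepsilon.\tag{26}$$

We claim that $\theta_+\lesssim\sqrt\varepsilon$. By (23) and (24), $\mathbb E\min\{1,|s(X)-s(Y)|\}\lesssim\sqrt\varepsilon$.

Let $S'$ be the Brenier map from $\tilde g$ to the untranslated $\tilde f$. Its Jacobian equation reads $s(Y)-s(S'(Y))=\log\det DS'(Y)$. So Lemma 7(a) gives $\mathbb E\min\{1,|s(S'(Y))-s(Y)|\}\lesssim\sqrt\varepsilon$.

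The variables $s(S'(Y))$ and $s(X)+\theta$ have the same law. Hence every $1$-Lipschitz $\chi:\mathbb R\to[0,1]$ satisfies

$$\mathbb E\chi(s(Y)+\theta)-\mathbb E\chi(s(Y))\lesssim\sqrt\varepsilon .$$

By Chebyshev's inequality for $\tilde G$, some interval $[u,u+1/2]$ contains $s(Y)$ with probability at least $c/d$. Take $\chi(\tau)=\min\{1,(\tau-u)_+\}$. If $\theta>0$, the left side is at least $(c/d)\min\{\theta,1/2\}$. This proves the claim.

Since $f$ and $G$ are probability densities, (26) now gives $\|f(\cdot+a)-G\|_1\lesssim\sqrt\varepsilon$. We already know that $\|g-G\|_1\le\varepsilon_1$. Finally,

$$h(x+(1-t)a)\ge\min\{f(x+a),g(x)\}$$

and $\int h\le1+\delta$, which gives the bound for $h$. ∎

## 8. Proofs of the corollaries

*Corollary 3.* Apply Theorem 1 to $1_A$, $1_B$ and the indicator of a measurable hull of $(1-t)A+tB$. Put $K=\{G>1/2\}$. Then $|E\triangle K|\le2\|1_E-G\|_1$ for every measurable $E$. ∎

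*Corollary 4.* Put $\rho=(\nabla V)_\#\mu$. Let $\mathcal T(\nu)$ be the maximum of $\mathbb E[\xi\cdot Y]$ over couplings of $\rho$ and $\nu$. With $V^*$ the Legendre transform,

$$c_V(x,y)=V(y)+V^*(\nabla V(x))-\nabla V(x)\cdot y.$$

So the deficit in the transport inequality equals

$$\mathcal D(\nu)=\int g\log g+\mathcal T(\nu)-\int V^*d\rho .$$

Choose a convex $U$ with $\mathcal T(\nu)=\int U\,d\nu+\int U^*d\rho$. The measure $\rho$ is centered and is not supported in a hyperplane. So $U^*$ is finite near $0$, and we may normalize $\int e^{-U}=1$. Then

$$\mathcal D(\nu)=\mathrm{Ent}(\nu\,|\,e^{-U}dx)+D,\qquad D=\int(U^*-V^*)\,d\rho .$$

Let $Z(z)=\inf_{x+y=2z}(V(x)+U(y))/2$, so that $Z^*=(V^*+U^*)/2$. Apply $\mathcal D\ge0$ to the normalized restriction $\nu'$ of $e^{-Z}$ to a ball, and use $\mathcal T(\nu')\le\int Z\,d\nu'+\int Z^*d\rho$. Letting the ball grow gives $\int e^{-Z}\le e^{D/2}$. In particular, $D\ge0$.

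If $D>1$, the conclusion is trivial. Otherwise, Theorem 1 with $t=1/2$ shows that $e^{-U}$ is within $Cn^C\sqrt D$ of a translate of $e^{-V}$. Pinsker's inequality gives $\|g-e^{-U}\|_1^2\le2\,\mathrm{Ent}(\nu\,|\,e^{-U}dx)$. The triangle inequality completes the proof. ∎
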